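\documentclass[12pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[width=16cm,height=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{notation}[proposition]{Notation}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\newtheorem{nonexample}[proposition]{Non-Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dv}{\operatorname{div}}
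\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Reflected Geodesics and the Localization of Random Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a real-valued random surface over a cube in $\Z^d$, $d\geq 2$, has a covariance matrix comparable to that of the discrete Gaussian free field whenever its potential is even, monotone and of superlogarithmic growth. In particular, such surfaces are localized for $d \geq 3$. This proves a conjecture of Brascamp, Lieb and Lebowitz from 1975 in the case of monotone potentials. The class contains the even convex potentials, among them the hammock potential, which describes a uniformly random Lipschitz function. The proof follows reflected geodesics in the polytope of Lipschitz functions.
\end{abstract}

\section{Introduction}

Let $\Lambda \subset \Z^d$ be a cube and let $U$ be an even function on the real line. The {\em random surface} with potential $U$ is the random function $\phi: \Z^d \to \R$ that vanishes outside $\Lambda$ and has the law
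\begin{equation} \label{Surface}
  \frac{1}{Z} \exp\Bigl(-\sum_{xy \in E} U(\phi_x - \phi_y)\Bigr) \prod_{x \in \Lambda} \dd \phi_x,
\end{equation}
where $E$ is the set of lattice edges with an endpoint in $\Lambda$. For $U(t) = t^2/2$, this is the discrete Gaussian free field, whose covariance is the Green function $G_\Lambda$. The size of the fluctuations is expected not to depend on the details of $U$, so that
\begin{equation} \label{Comparison}
  c \ip{f}{G_\Lambda f} \leq \Var \ip{f}{\phi} \leq C \ip{f}{G_\Lambda f}, \qquad f \in \R^\Lambda,
\end{equation}
with constants independent of $\Lambda$. For $d \geq 3$, this implies that the surface is {\em localized}: the variance of $\phi_x$ stays bounded as $\Lambda$ grows. Brascamp, Lieb and Lebowitz \cite{BLL} conjectured localization for all $U$ such that $e^{-\alpha U}$ is integrable for every $\alpha>0$, and proved it when $U''$ is bounded below by a positive constant. Their argument gives nothing for the {\em hammock potential}, which is zero on $[-1,1]$ and infinite elsewhere. In that case, \eqref{Surface} is the uniform distribution on the polytope of Lipschitz functions, and its density has no curvature to exploit.

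Later work has weakened the assumption on $U$ considerably. Magazinov and Peled \cite{MagazinovPeled} proved localization for convex $U$ with $U''>0$ almost everywhere. Dario \cite{Dario} treated, on the torus, convex $C^2$ potentials whose second derivative may vanish on an interval but grows like a power at infinity. Sellke \cite{Sellke} dispensed with convexity, assuming instead that $U'(t) \geq \min\{\varepsilon t, (1+\varepsilon)/t\}$ for $t>0$. For {\em integer-valued} Lipschitz functions, Peled \cite{Peled} proved localization in sufficiently high dimensions. In the opposite direction, Mi{\l}o\'s and Peled \cite{MilosPeled} obtained a logarithmic lower bound on the two-dimensional torus that covers the hammock potential. To our knowledge, localization for the hammock potential, and hence for general convex potentials, has remained open in every dimension $d \geq 3$.

\medskip

In this paper, we prove \eqref{Comparison} for all $d \geq 2$ and for every potential in the conjecture that is nondecreasing on $[0,\infty)$. No smoothness, convexity or strict monotonicity is required. For a uniformly random Lipschitz function on a cube, we obtain in particular
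\begin{equation*}
  \sup_{\Lambda} \max_{x \in \Lambda} \E\, \phi_x^2 < \infty \qquad \text{if } d \geq 3.
\end{equation*}
The main point is the upper bound. The lower bound is obtained by a deformation argument in the spirit of \cite{Richthammer, MilosPeled}. We do not treat non-monotone potentials, and \cite{Sellke} covers some heavy-tailed potentials and graphs that we do not.

Our proof builds on two observations from Ludewig's construction of path integrals on manifolds with boundary \cite{Ludewig}. First, the billiard flow preserves volume, so that averages along it obey $L^2$ bounds. Second, if a function satisfies the Neumann condition, then its derivative along a reflected geodesic is continuous at the reflections. We apply these observations in the polytope of Lipschitz functions. There, a reflection hands the velocity from one lattice site to a neighbor, so a reflected geodesic compares partial derivatives belonging to different sites. This takes us out of any region in which the surface is nearly frozen, at a cost that is polynomial in the diameter of the region, however rigid the region may be. Outside such regions, a local Poincar\'e inequality suffices.

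Several other ingredients are borrowed. Estimating a variance through the Hessian of the solution of a Poisson equation is the method of Helffer and Sj\"ostrand \cite{HS}; see \cite{NaddafSpencer} for random surfaces and \cite{Klartag} for convex bodies. Eberle and L\"orler \cite{EberleLoerler} combined such Hessian estimates with billiards to bound relaxation times. The idea that an edge contributes as soon as the dynamics can activate it appears in \cite{Dario}. The geodesics we use are the event chains of \cite{BKW}. Lemma~\ref{LemmaSlack} is a variant of a theorem of Cohen-Alloro and Peled \cite{CohenAlloroPeled}, for which we give a short proof from the Brunn--Minkowski inequality.

\medskip

We proceed as follows. We first write the surface as a mixture of uniform distributions on polytopes and introduce the relevant boundary condition. Next, we study reflected geodesics in these polytopes and show that frozen regions are small. The last part contains the statement and the proof of the covariance bounds.

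\section{Monotone Potentials and Tangential Fields}

Throughout, $d \geq 2$ and $\Lambda \subset \Z^d$ is finite and nonempty. Elements of $\R^\Lambda$ are extended by zero to $\Z^d$. A {\em path} is a nearest-neighbor path. Two vertices are {\em $*$-adjacent} if they have $\ell^\infty$-distance one, and $B_R(x)$ is the closed $\ell^\infty$-ball of radius $R$ in $\Z^d$. We orient each edge $e = ab \in E$ arbitrarily and write $\nabla_e \psi = \psi_a - \psi_b$ and $\|\nabla\psi\|^2 = \sum_{e \in E} |\nabla_e\psi|^2$. The Green function is characterized by
\begin{equation} \label{Green}
  \ip{f}{h} = \sum_{e \in E} \nabla_e \psi \, \nabla_e h \quad \text{for all } h \in \R^\Lambda, \qquad \text{where } \psi = G_\Lambda f.
\end{equation}
In particular, $\ip{f}{G_\Lambda f} = \|\nabla \psi\|^2$. The symbols $D$, $\dv$ and $\Delta$ refer to differentiation in the Euclidean space $\R^\Lambda$, whose standard basis is $(\e_x)$. Matrices carry the Hilbert--Schmidt norm. The positive constants $c, C$ depend only on $d$ and $U$.

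\begin{definition}[Monotone Potentials] \label{DefMonotone}
A function $U: \R \to \R \cup \{+\infty\}$ is a {\em monotone potential} if it is even, finite near zero, nondecreasing on $[0,\infty)$, and if $\int |t|^k e^{-U(t)} \dd t < \infty$ for all $k \geq 0$.
\end{definition}

The integrability condition follows from that of \cite{BLL}, because monotonicity gives $t e^{-\alpha U(t)} \leq \int e^{-\alpha U}$ for all $\alpha, t > 0$.

\begin{example}[Convex Potentials]
Every even convex $U$ with $0 < \int e^{-U} < \infty$ is a monotone potential. This includes the hammock potential and $U(t) = \max\{|t|-1, 0\}$. Non-convex examples are $|t|^{1/2}$ and $\lfloor |t| \rfloor$.
\end{example}

\begin{nonexample}[Double Wells]
The potential $(t^2-1)^2$ falls under the conjecture of \cite{BLL}, but it is not monotone.
\end{nonexample}

Fix a monotone potential, normalized by $U(0+) = 0$. There is a probability measure $\nu$ on $(0,\infty)$ with $e^{-U(t)} = \nu([|t|, \infty))$ for almost all $t$. We attach a {\em width} $w_e>0$ to each edge and let $\PP$ be the probability measure on pairs $(\phi, w)$ proportional to
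\begin{equation} \label{JointLaw}
  \prod_{e \in E} \one\bigl\{|\nabla_e \phi| \leq w_e\bigr\} \, \nu(\dd w_e) \prod_{x \in \Lambda} \dd \phi_x.
\end{equation}
The law of $\phi$ under $\PP$ is \eqref{Surface}. Given $\phi$, the widths are independent. Given $w$, the law of $\phi$ is the uniform distribution $\mu_w$ on the symmetric convex polytope
\begin{equation*}
  K_w := \bigl\{ \phi \in \R^\Lambda \mid |\nabla_e \phi| \leq w_e \text{ for all } e \in E \bigr\}.
\end{equation*}
For the hammock potential, all widths are equal to one.

\begin{notation}[Slack]
For either orientation $(a,b)$ of an edge $e \in E$, and for $z \in \Lambda$, set
\begin{equation*}
  s_{ab}(\phi) := w_e - (\phi_a - \phi_b), \qquad s_e := \min\{s_{ab}, s_{ba}\}, \qquad \sigma_z := \min_{e \ni z} s_e.
\end{equation*}
Each facet of $K_w$ lies in a hyperplane $\{s_{ab} = 0\}$. We write $\|\cdot\|_w$ for the norm of $L^2(\mu_w)$.
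\end{notation}

\begin{definition}[Tangential Fields]
A {\em tangential field} on $K_w$ is a vector field $g = (g_z)_{z \in \Lambda}$ of Sobolev class $H^1$ that is $C^1$ up to the boundary away from the faces of codimension at least two, and that is tangent to the facets. With the convention $g_z = 0$ for $z \notin \Lambda$, the last condition reads
\begin{equation} \label{Tangential}
  g_a = g_b \quad \text{in the relative interior of a facet contained in } \{s_{ab} = 0\}.
\end{equation}
\end{definition}

\begin{remark}
Condition \eqref{Tangential} says that $g$ is fixed by the reflection in the facet. It is the zeroth-order part of the involutive boundary condition of \cite{Ludewig} associated with this reflection.
\end{remark}

\subsection{Reflected Geodesics in the Lipschitz Polytope}

For $a, b \in \Lambda$, the reflection in the hyperplane $\{s_{ab} = 0\}$ turns the velocity $\e_a$ into $\e_b$. A reflected geodesic that starts in a coordinate direction therefore moves only one height at a time.

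\begin{definition}[Stopped Geodesics] \label{DefGeodesic}
Fix $w$, a cube $Q = B_R(o)$ with $R \geq 1$, and $x \in Q$. For $\phi$ in the interior of $K_w$, we define a curve $\gamma$ with $\gamma(0) = \phi$ as follows.
\begin{enumerate}[(i)]
  \item Initially, $x$ is the {\em active} vertex.
  \item While $a \in Q \cap \Lambda$ is active, $\dot{\gamma} = \e_a$.
  \item When $\gamma$ reaches the relative interior of a facet in $\{s_{ab} = 0\}$, the vertex $b$ becomes active. If several $b$ define this facet, they all lie outside $\Lambda$, and we use a fixed one.
  \item The curve stops at the first time $T$ at which the active vertex is not in $Q \cap \Lambda$.
\end{enumerate}
If $\gamma$ reaches a face of codimension at least two, we call $\phi$ {\em singular}. Otherwise, the successive active vertices, including the last one, form a path in $B_{R+1}(o)$, the {\em itinerary} of $x$.
\end{definition}

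In the next two lemmas, $W$ denotes the largest width of an edge with an endpoint in $Q \cap \Lambda$.

\begin{lemma}[Preservation of Volume] \label{LemmaFlow}
Almost every $\phi$ is non-singular. For such $\phi$, the curve stops after finitely many reflections, and $T \leq T_0 := 2(2R+1)^{d+1} W$. Moreover, for every measurable $H \geq 0$,
\begin{equation} \label{Liouville}
  \int \int_0^T H\bigl(\gamma(t)\bigr)\, \dd t \, \dd\mu_w(\phi) \leq T_0\, |Q| \int H \,\dd \mu_w.
\end{equation}
\end{lemma}

\begin{proof}
Only the heights in $Q \cap \Lambda$ move. They never decrease, and their sum grows at unit speed. Each vertex of $Q \cap \Lambda$ is joined to the complement of this set by a straight path of at most $2R+1$ edges, and the gradient along each of these edges can change by at most $2W$. Hence the curve runs for time at most $T_0$.

If there were infinitely many reflections, $\gamma$ would converge to some $\phi^*$, and $s_{ab}(\phi^*) = 0$ for every oriented edge used infinitely often. These edges contain a directed cycle. Summing $\phi^*_a - \phi^*_b = w_{ab} > 0$ around it gives a contradiction.

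Once the sequence of facets met before time $t$ is prescribed, we have $\gamma(t) = \varrho(\phi + t\e_x)$, where $\varrho$ is the corresponding product of affine reflections. So the singular points lie in countably many sets of the form $\varrho^{-1}(A) + \R \e_x$, with $A$ a face of codimension at least two. These are null sets.

Finally, fix $t>0$ and $a \in Q \cap \Lambda$. Consider the non-singular $\phi$ for which $t<T$, the time $t$ is not a reflection time, and $a$ is active at time $t$. On this set, the map $\phi \mapsto \gamma(t)$ is piecewise an isometry, with countably many pieces. It is also injective, because $\phi$ is recovered by running the billiard from $\gamma(t)$ with velocity $-\e_a$. Hence the integral of $H(\gamma(t))$ over this set is at most $\int H \dd\mu_w$. Summing over $a$ and integrating over $t \in [0, T_0]$ gives \eqref{Liouville}.
\end{proof}

\begin{lemma}[Transport along the Itinerary] \label{LemmaTransport}
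For every tangential field $g$, there is a function $\Xi \geq 0$ on $K_w$ such that, for almost all $\phi$ and all $z$ in the itinerary of $x$,
\begin{equation*}
  |g_x(\phi) - g_z(\phi)| \leq \Xi(\phi), \qquad \text{and} \qquad \|\Xi\|_w \leq C R^{2d}\, W \sum_{v \in B_{R+1}(o)} \|Dg_v\|_w.
\end{equation*}
\end{lemma}

\begin{proof}
Let $a(t)$ be the active vertex. By \eqref{Tangential}, the function $t \mapsto g_{a(t)}(\gamma(t))$ is continuous on $[0,T]$, including the times at which $a(t)$ changes. If $z$ becomes active at time $\tau$, we therefore have
\begin{align*}
  g_z\bigl(\gamma(\tau)\bigr) - g_x(\phi) &= \int_0^\tau \ip{Dg_{a(t)}(\gamma(t))}{\e_{a(t)}}\, \dd t, \\
  g_z\bigl(\gamma(\tau)\bigr) - g_z(\phi) &= \int_0^\tau \ip{Dg_{z}(\gamma(t))}{\e_{a(t)}}\, \dd t.
\end{align*}
Set $H := \sum_{v \in B_{R+1}(o)} |Dg_v|$ and $\Xi := 2 \int_0^T H(\gamma(t)) \dd t$. Subtracting the two identities gives the first claim. The Cauchy--Schwarz inequality in $t$ and \eqref{Liouville}, applied to $H^2$, give $\|\Xi\|_w \leq 2 T_0 |Q|^{1/2} \|H\|_w$. This is the second claim, since $3d/2 + 1 \leq 2d$.
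\end{proof}

Note that this estimate requires no lower bound on the widths or the slacks.

\subsection{Good Vertices and Frozen Clusters}

Let $\tilde{\nu}$ be the probability measure proportional to $t\, \nu(\dd t)$. By Def.~\ref{DefMonotone}, all its moments are finite.

\begin{lemma}[Large Widths] \label{LemmaWidth}
Given all other widths, $w_e$ is stochastically dominated by $\tilde{\nu}$.
\end{lemma}

\begin{proof}
The conditional law is proportional to $|K_w|\, \nu(\dd w_e)$. Up to a constant factor, $|K_w| = \int_{-w_e}^{w_e} v(t) \dd t$, where $v(t)$ is the volume of the section $\{\nabla_e \phi = t\}$ of the symmetric convex set defined by the other edges. By Brunn's theorem, $v$ is even and nonincreasing on $[0,\infty)$. Hence $|K_w|/w_e$ is nonincreasing in $w_e$. The conditional law thus has a nonincreasing density with respect to $\tilde{\nu}$, which implies the claim.
\end{proof}

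\begin{lemma}[Small Slack] \label{LemmaSlack}
There is a function $\delta: (0,\infty) \to [0,1]$, depending only on $d$ and $U$, with $\delta(\varepsilon) \to 0$ as $\varepsilon \to 0$, such that for all $S \subseteq \Lambda$,
\begin{equation*}
  \PP\bigl(\sigma_z \leq \varepsilon \text{ for all } z \in S\bigr) \leq \delta(\varepsilon)^{|S|}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $Y \subseteq \Lambda$ contain no two adjacent vertices. Fix $w$, and suppose first that all edges meeting $Y$ have width at least $\alpha>0$. For each $z \in Y$, choose one incident edge $e(z)$ and a sign for each of the $2d$ incident edges. Let $A$ be the set of $\phi \in K_w$ whose gradients on these edges have the chosen signs (zero being allowed) and which satisfy $s_{e(z)} \leq \varepsilon$ for all $z \in Y$. We may assume that $A$ is nonempty. Then $A' := \frac{1}{2}(A - A)$ is contained in $K_w$, and $|A'| \geq |A|$ by the Brunn--Minkowski inequality. On $A'$, we have
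\begin{equation*}
  |\nabla_e \phi| \leq w_e/2 \quad \text{for all } e \text{ meeting } Y, \qquad |\nabla_{e(z)}\phi| \leq \varepsilon/2 \quad \text{for all } z \in Y.
\end{equation*}
Condition on the heights outside $Y$. The heights in $Y$ are then independent and uniform on intervals. If the fiber meets $A'$, the first inequality shows that these intervals have length at least $\alpha$. The second confines each height to an interval of length $\varepsilon$. Hence $\mu_w(A) \leq \mu_w(A') \leq (\varepsilon/\alpha)^{|Y|}$. There are $(2d \cdot 4^d)^{|Y|}$ choices of edges and signs.

For arbitrary $w$, apply this to those $z \in Y$ that are not incident to an edge of width less than $\alpha$. We obtain
\begin{equation*}
  \mu_w\bigl(\sigma_z \leq \varepsilon \text{ for all } z \in Y\bigr) \leq \prod_{z \in Y} \Bigl( 2d \cdot 4^d \frac{\varepsilon}{\alpha} + \one\bigl\{\min_{e \ni z} w_e < \alpha\bigr\} \Bigr).
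\end{equation*}
Given $\phi$, the factors on the right are independent. Moreover, $w_e$ then has the law $\nu$ conditioned on $[|\nabla_e\phi|, \infty)$, so it is less than $\alpha$ with probability at most $\nu((0,\alpha])$. Take expectations with $\alpha = \sqrt{\varepsilon}$. As $\Z^d$ is bipartite, we can choose $Y \subseteq S$ with $|Y| \geq |S|/2$. The lemma follows with
\begin{equation*}
  \delta(\varepsilon)^2 := \min\bigl\{1,\; 2d \cdot 4^d \sqrt{\varepsilon} + 2d\, \nu\bigl((0, \sqrt{\varepsilon}\,]\bigr)\bigr\}. \qedhere
\end{equation*}
\end{proof}

\begin{definition}[Good Vertices] \label{DefGood}
Let $r \geq 1$ be an integer, $M := \sqrt{r}$ and $\theta > 0$. A vertex $x \in \Z^d$ is {\em good} for $(\phi, w)$ if the following hold for $B := B_r(x) \cap \Lambda$.
\begin{enumerate}[(i)]
  \item Every edge with an endpoint in $B$ has width at most $M$.
  \item We have $\sigma_z \geq \theta$ for all $z \in B$.
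  \item Along every self-avoiding path of $r$ vertices in $B$, the sum of the $\sigma_z$ exceeds $6M$.
\end{enumerate}
Otherwise, $x$ is {\em bad}. For $e = xy \in E$, the {\em frozen cluster} $\mathcal{C}_e$ is the $*$-connected component containing $x$ of the set formed by $x$, $y$ and all bad vertices. We set
\begin{equation*}
  \mathcal{R}_e := 1 + \max_{z \in \mathcal{C}_e} \|z - x\|_\infty.
\end{equation*}
\end{definition}

Vertices far from $\Lambda$ are good, so $\mathcal{C}_e$ is finite.

\begin{lemma}[Frozen Clusters are Small] \label{LemmaClusters}
One can choose $r$ and $\theta$, depending only on $d$ and $U$, such that $\PP(\mathcal{R}_e \geq R) \leq C e^{-cR}$ for all $e \in E$ and all $R$.
\end{lemma}

\begin{proof}
Consider $m$ vertices whose mutual $\ell^\infty$-distances exceed $3r$, so that no edge meets two of their cubes of radius $r$. By Lemmas \ref{LemmaWidth} and \ref{LemmaSlack} and a union bound, the probability that all of them violate (i), respectively (ii), respectively (iii), is at most $q_1^m$, $q_2^m$, $q_3^m$, where
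\begin{gather*}
  q_1 = 2d(2r+1)^d\, \tilde{\nu}\bigl((\sqrt{r}, \infty)\bigr), \qquad q_2 = (2r+1)^d \delta(\theta), \\
  q_3 = (2r+1)^d (4d)^r \delta\bigl(12/\sqrt{r}\bigr)^{r/2}.
\end{gather*}
For $q_3$, we used that a path violating (iii) has at least $r/2$ vertices with $\sigma_z \leq 12/\sqrt{r}$. Both $q_1$ and $q_3$ decay faster than any power of $r$. Choosing first $r$ and then $\theta$, we can therefore arrange that $q := \max_i q_i$ satisfies $3(6r+3)^d q^{1/3} \leq 1/2$. Among $n$ bad vertices, at least $n/3$ violate the same condition. So $n$ given vertices with mutual distances exceeding $3r$ are all bad with probability at most $3^n q^{n/3}$.

If $\mathcal{R}_e \geq R \geq 3$, there is a $*$-connected sequence of bad vertices that starts at some $v_1$ with $\|v_1 - x\|_\infty = 2$ and ends at distance at least $R-1$ from $x$. Let $v_{j+1}$ be the vertex following its last visit to $B_{3r}(v_j)$, as long as there is one. The $v_j$ have mutual distances exceeding $3r$, and $\|v_{j+1} - v_j\|_\infty = 3r+1$. There are at least $n := \lceil (R-2)/(3r+1) \rceil$ of them. Since there are at most $(6r+3)^{dn}$ choices for $v_1, \dots, v_n$, we get $\PP(\mathcal{R}_e \geq R) \leq 2^{-n}$.
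\end{proof}

From now on, $r$ and $\theta$ are fixed in this way.

\subsection{Covariance Bounds}

We say that $\Lambda$ {\em has no holes} if all connected components of $\Z^d \setminus \Lambda$ are infinite. Cubes and balls are examples.

\begin{theorem}[Comparison with the Gaussian Free Field] \label{MainTheorem}
Let $d \geq 2$ and let $U$ be a monotone potential. There are constants $c, C>0$, depending only on $d$ and $U$, such that for every finite $\Lambda \subset \Z^d$ without holes and every $f \in \R^\Lambda$, the random surface \eqref{Surface} satisfies
\begin{equation*}
  c \ip{f}{G_\Lambda f} \leq \Var \ip{f}{\phi} \leq C \ip{f}{G_\Lambda f}.
\end{equation*}
The lower bound holds for every finite $\Lambda$.
\end{theorem}

\begin{example}[Localization]
Taking $f = \e_x$ shows that $\E\, \phi_x^2$ is comparable to $G_\Lambda(x,x)$. For $d \geq 3$, this is at most $G_{\Z^d}(0,0) < \infty$, so the surface is localized. For $d = 2$, the variance at the center of a square of side length $L \geq 2$ is of order $\log L$.
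\end{example}

\begin{corollary}[Convex Potentials] \label{CorConvex}
Let $U$ be even and convex with $0 < \int e^{-U} < \infty$, and set $\ell := \int_0^\infty e^{U(0) - U(t)} \dd t$. Then Thm.~\ref{MainTheorem} holds with constants $c_d \ell^2$ and $C_d \ell^2$, where $c_d$, $C_d$ depend only on $d$. Furthermore, if $\Lambda$ has no holes, then every Lipschitz function $F$ on $\R^\Lambda$ satisfies
\begin{equation} \label{BL}
  \Var F(\phi) \leq C'_d\, \ell^2\, \E \ip{DF}{G_\Lambda DF}.
\end{equation}
\end{corollary}

\begin{proof}
By scaling, assume $U(0) = 0$ and $\ell = 1$. The proof of Thm.~\ref{MainTheorem} uses $U$ only through upper bounds on $\nu((0,\alpha])$ for small $\alpha$ and on the moments of $\tilde{\nu}$. Convexity gives $U(t) \geq t\,U(\alpha)/\alpha$ for $t \geq \alpha$. Hence $1 \leq \alpha + \alpha/U(\alpha)$, and so $\nu((0,\alpha]) \leq 2\alpha$ for $\alpha \leq 1/2$. Also $e^{-U(2)} \leq 1/2$, so $e^{-U(t)} \leq 2^{-t/2}$ for $t \geq 2$. Both bounds are independent of $U$, which gives the first claim.

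For the second, we use the recent solution of the Kannan--Lov\'asz--Simonovits conjecture \cite{BKL}: a log-concave probability measure with covariance matrix $A$ satisfies $\Var F \leq C_0 \E\ip{DF}{A\, DF}$ with a universal constant $C_0$. By the first claim, $A \leq C_d G_\Lambda$.
\end{proof}

Thus the Brascamp--Lieb inequality for random surfaces holds, up to a constant, without strict convexity. The preprint \cite{BKL} is used only for \eqref{BL}.

\medskip

The upper bound in Thm.~\ref{MainTheorem} rests on the following classical estimate; see \cite[Sections~3.1 and 3.2]{Grisvard}.

\begin{proposition}[The Neumann Problem] \label{PropNeumann}
Let $K \subset \R^n$ be a convex body and let $F \in L^2(K)$ have mean zero. Then the weak solution of $-\Delta u = F$ with Neumann boundary conditions lies in $H^2(K)$, and $\int_K |D^2 u|^2 \leq \int_K F^2$.
\end{proposition}

For smooth $K$, the inequality is Reilly's formula, and the general case follows by approximation. In addition, we will establish the following two results.

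\begin{proposition} \label{PropUpper}
Suppose that $\Lambda$ has no holes. There are numbers $k_w(e,z) \geq 0$, measurable in $w$, such that every tangential field $g$ on $K_w$ satisfies
\begin{equation*}
  \int |\nabla_e g| \, \dd\mu_w \leq \sum_{z \in \Lambda} k_w(e,z) \|Dg_z\|_w \qquad \text{for all } e \in E,
\end{equation*}
and such that $\bigl(\E\, k_w(e,z)^2\bigr)^{1/2} \leq C e^{-c\, \mathrm{dist}(e,z)}$.
\end{proposition}

\begin{proposition} \label{PropLower}
For every $\psi \in \R^\Lambda$, there is a measurable map $(\phi, w) \mapsto X \in \R^\Lambda$ which, for each $w$, is a Lipschitz vector field on $K_w$ tangent to the facets, and which satisfies
\begin{equation*}
  \E \|\nabla(X - \psi)\|^2 \leq \tfrac{1}{4} \|\nabla\psi\|^2, \qquad \E (\dv X)^2 \leq C \|\nabla\psi\|^2.
\end{equation*}
\end{proposition}

We first deduce the theorem from these propositions.

\begin{proof}[Proof of Thm.~\ref{MainTheorem}]
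Let $F(\phi) := \ip{f}{\phi}$ and $\psi := G_\Lambda f$. By symmetry, $F$ has mean zero under each $\mu_w$, so $\Var F = \E \|F\|_w^2$.

Fix $w$, let $u$ solve $-\Delta u = F$ on $K_w$ with Neumann boundary conditions, and set $g := Du$. Near a relative interior point of a facet, the even reflection of $u$ solves a Poisson equation with a Lipschitz right-hand side, so it is $C^2$. Together with Prop.~\ref{PropNeumann}, this shows that $g$ is a tangential field with
\begin{equation*}
  \sum_{z \in \Lambda} \|Dg_z\|_w^2 \leq \|F\|_w^2.
\end{equation*}
Testing the equation against $F$, and then using \eqref{Green} and Prop.~\ref{PropUpper}, we find
\begin{equation*}
  \|F\|_w^2 = \int \ip{f}{g}\, \dd\mu_w = \sum_{e} \nabla_e \psi \int \nabla_e g\, \dd\mu_w \leq \sum_{z} \|Dg_z\|_w \sum_e |\nabla_e\psi|\, k_w(e,z).
\end{equation*}
The Cauchy--Schwarz inequality now gives $\|F\|_w^2 \leq \sum_z \bigl(\sum_e |\nabla_e\psi| k_w(e,z)\bigr)^2$. Taking expectations, and applying Minkowski's inequality and then the Schur test, we obtain
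\begin{equation*}
  \Var F \leq \sum_z \Bigl( \sum_e |\nabla_e\psi|\, C e^{-c\,\mathrm{dist}(e,z)} \Bigr)^2 \leq C \|\nabla\psi\|^2 = C\ip{f}{G_\Lambda f}.
\end{equation*}

For the lower bound, take $X$ from Prop.~\ref{PropLower}. By \eqref{Green}, we have $\E\ip{f}{X} \geq \frac{1}{2}\|\nabla\psi\|^2$. On the other hand, the divergence theorem on each $K_w$ gives
\begin{equation*}
  \E \ip{f}{X} = -\E\bigl[F \dv X\bigr] \leq C (\Var F)^{1/2} \|\nabla\psi\|.
\end{equation*}
Hence $\Var F \geq c\|\nabla\psi\|^2$.
\end{proof}

It remains to prove Props.~\ref{PropUpper} and \ref{PropLower}. For the first, Lemma~\ref{LemmaTransport} will take us out of a frozen cluster, and the next lemma will take us around it.

\begin{lemma}[Edges at a Good Vertex] \label{LemmaLocal}
For all $w$, all tangential fields $g$ on $K_w$ and all neighbors $x, y \in \Z^d$,
\begin{equation*}
  \bigl\| \one\{x \text{ is good}\}\, (g_x - g_y) \bigr\|_w \leq C \sum_{z \in B_r(x)} \|Dg_z\|_w.
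\end{equation*}
\end{lemma}

\begin{proof}
We may assume $xy \in E$, as otherwise $g_x = g_y = 0$. Let $B := B_r(x) \cap \Lambda$ and $N := |B|$. Fix the heights outside $B$, and let $K' \subset \R^B$ be the resulting fiber of $K_w$. Suppose that $K'$ contains a point $\phi$ for which $x$ is good. By Fubini's theorem, it suffices to show that
\begin{equation} \label{FiberEstimate}
  \int_{K'} (g_x - g_y)^2 \leq C \sum_{z \in B} \int_{K'} |Dg_z|^2
\end{equation}
for almost every such fiber. We may thus assume that $g$ is of class $H^1$ on $K'$, and that the faces of $K_w$ of codimension at least two meet $K'$ in a set of $(N-1)$-dimensional measure zero.

By (ii) of Def.~\ref{DefGood}, $\phi$ is an interior point of $K'$. By (i), the diameter of $K'$ is at most $2M(2r+1)\sqrt{N} \leq C$. To each facet of $K'$, assign one oriented edge $(a,b)$ meeting $B$ such that $s_{ab}$ vanishes on the facet, and call this facet $\Phi_{ab}$. Then $g_a = g_b$ almost everywhere on $\Phi_{ab}$. The gradient of $s_{ab}$ in $\R^B$ has length $n_{ab} \in \{1, \sqrt{2}\}$.

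{\em Step 1.} We show that $x$ and $y$ are linked by large facets. Let $\beta := N/M$, and let $\omega$ be the probability density on $K'$ proportional to $\exp(\beta(\chi_x - \chi_y))$, $\chi \in K'$. Since $|\chi_x - \chi_y| \leq M$, we have $\omega \leq e^{2N}/|K'|$. Set
\begin{equation*}
  p_{ab} := \frac{1}{n_{ab}} \int_{\Phi_{ab}} \omega,
\end{equation*}
and $p_{ab} := 0$ if no facet is assigned to $(a,b)$. The divergence theorem, applied to the vector fields $\omega\, \e_z$ for $z \in B$ and $\omega(\chi)(\chi - \phi)$, gives
\begin{align}
  \sum_b p_{zb} - \sum_a p_{az} &= \beta\bigl(\one\{z = x\} - \one\{z = y\}\bigr), \label{FlowIdentity} \\
  \sum_{(a,b)} p_{ab}\, s_{ab}(\phi) &= N + \beta \int_{K'} \omega(\chi) \bigl( \chi_x - \chi_y - \phi_x + \phi_y \bigr) \dd\chi \leq 3M\beta. \label{Virial}
\end{align}
Merge all vertices outside $B$ into a single vertex. By \eqref{FlowIdentity}, $p$ is a nonnegative flow of value $\beta$ from $x$ to $y$ in the resulting multigraph. Decompose it into cycles and at most $4dN$ simple paths from $x$ to $y$, the weights of the paths adding up to $\beta$. By \eqref{Virial}, the paths along which the $s_{ab}(\phi)$ add up to at most $6M$ carry weight at least $\beta/2$. So one of them, say $\pi$, has weight at least $\beta/(8dN) = 1/(8dM)$. The bound on $\omega$ then gives
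\begin{equation} \label{LargeFacets}
  |\Phi_{ab}| \geq c\, |K'| \qquad \text{for all } (a,b) \in \pi.
\end{equation}

Suppose that an edge of $\pi$ had an endpoint in $\Lambda \setminus B$, hence outside $B_r(x)$. The part of $\pi$ joining this edge to $x$ or to $y$ within $B$ would be a self-avoiding lattice path with at least $r$ vertices. By (iii), its slacks would add up to more than $6M$, which is a contradiction. So $\pi$ can enter and leave the merged vertex only at vertices outside $\Lambda$, where $g$ vanishes. Consequently,
\begin{equation} \label{Telescope}
  g_x - g_y = \sum_{(a,b) \in \pi} (g_a - g_b),
\end{equation}
and only components $g_z$ with $z \in B$ contribute to this sum.

{\em Step 2.} Let $(a,b) \in \pi$ and $h := g_a - g_b$, and let $\bar{h}$ be the mean of $h$ on $K'$. The Poincar\'e inequality for convex sets \cite{PayneWeinberger, Bebendorf} gives
\begin{equation} \label{Poincare}
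  \int_{K'} (h - \bar{h})^2 \leq \operatorname{diam}(K')^2 \int_{K'} |Dh|^2.
\end{equation}
Apply the divergence theorem to the vector field $(h - \bar{h})^2 (\chi - \phi)$. All boundary terms are nonnegative. On $\Phi_{ab}$, we have $h = 0$, and the normal component of $\chi - \phi$ is $s_{ab}(\phi)/n_{ab} \geq \theta/\sqrt{2}$. Therefore
\begin{equation*}
  \frac{\theta}{\sqrt{2}} |\Phi_{ab}|\, \bar{h}^2 \leq \int_{K'} \Bigl( N (h - \bar{h})^2 + 2\operatorname{diam}(K') |h - \bar{h}| |Dh| \Bigr) \leq C \int_{K'} |Dh|^2.
\end{equation*}
With \eqref{LargeFacets} and \eqref{Poincare}, this yields $\int_{K'} h^2 \leq C \int_{K'} |Dh|^2$. As $\pi$ has at most $N$ edges, \eqref{FiberEstimate} follows from \eqref{Telescope}.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{PropUpper}]
Fix $e = xy$. Let $\partial\mathcal{C}_e$ be the set of vertices that are $*$-adjacent to $\mathcal{C}_e$ and can be joined to infinity by a path avoiding $\mathcal{C}_e$. All of them are good. We use the following fact: for a finite $*$-connected subset of $\Z^d$, this exterior boundary is connected with respect to nearest-neighbor adjacency (see \cite[Lemma~2.23]{Kesten} or \cite{Timar}).

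{\em Step 1.} Fix $w$ and $R \geq 2$, and let $Q := B_R(x)$. Let $W_R$ be the largest width of an edge meeting $Q \cap \Lambda$. Let $\Xi_x$ and $\Xi_y$ be the functions given by Lemma~\ref{LemmaTransport} for the cube $Q$ and the starting vertices $x$ and $y$. On the event $\{\mathcal{R}_e = R\}$, we have $\partial\mathcal{C}_e \subseteq Q$. We claim that for almost every $\phi$ in this event, there is $x^* \in \partial\mathcal{C}_e$ with $|g_x - g_{x^*}| \leq \Xi_x$.

The itinerary of $x$ ends at a vertex $v \notin Q \cap \Lambda$. Extend it to infinity: outside $Q$ if $v \notin Q$, and outside $\Lambda$ otherwise. The latter is possible because $\Lambda$ has no holes. Let $x^*$ be the vertex following the last visit of the extended path to $\mathcal{C}_e$. Then $x^* \in \partial\mathcal{C}_e \subseteq Q$. So either $x^*$ belongs to the itinerary, or both $x^*$ and $v$ lie outside $\Lambda$, in which case $g_{x^*} = g_v = 0$. In both cases, Lemma~\ref{LemmaTransport} gives the claim.

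In the same way, we obtain $y^* \in \partial\mathcal{C}_e$ with $|g_y - g_{y^*}| \leq \Xi_y$. Joining $x^*$ to $y^*$ by a self-avoiding path in $\partial\mathcal{C}_e$, we get
\begin{equation*}
  |g_x - g_y| \leq \Xi_x + \Xi_y + \sum_{a \in Q} \sum_{b \sim a} \one\{a \text{ is good}\}\, |g_a - g_b|
\end{equation*}
almost everywhere on $\{\mathcal{R}_e = R\}$.

{\em Step 2.} By the Cauchy--Schwarz inequality and Lemmas \ref{LemmaTransport} and \ref{LemmaLocal},
\begin{equation*}
  \int_{\{\mathcal{R}_e = R\}} |\nabla_e g|\, \dd\mu_w \leq \kappa_R \sum_{z \in B_{R+r}(x)} \|Dg_z\|_w, \qquad \kappa_R := C R^{2d} (1 + W_R)\, \mu_w(\mathcal{R}_e = R)^{1/2}.
\end{equation*}
Summing over $R$ proves the first assertion, with $k_w(e,z)$ the sum of the $\kappa_R$ over all $R \geq \max\{2, \|z - x\|_\infty - r\}$. Lemma~\ref{LemmaWidth} gives $\E\, W_R^4 \leq C R^d$. Together with Lemma~\ref{LemmaClusters}, this implies
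\begin{equation*}
  \E\, \kappa_R^2 = C R^{4d}\, \E\bigl[(1+W_R)^2 \one\{\mathcal{R}_e = R\}\bigr] \leq C R^{5d}\, \PP(\mathcal{R}_e = R)^{1/2} \leq C e^{-cR}.
\end{equation*}
The second assertion now follows from Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{PropLower}]
{\em Step 1.} For $\tau>0$, call $e \in E$ {\em $\tau$-tight} if $s_e < \tau$. The {\em $\tau$-clusters} are the components of the graph on $\Z^d$ formed by these edges. Let $\Pi_\tau\psi$ be equal to the average of $\psi$ on each $\tau$-cluster contained in $\Lambda$, and to zero on the other clusters. For $\varepsilon>0$, to be chosen below, set
\begin{equation*}
  X := \frac{1}{\varepsilon} \int_0^\varepsilon \Pi_\tau \psi \, \dd\tau.
\end{equation*}
The slacks are Lipschitz in $\phi$, and hence so is $X$. Since $\nabla_e \Pi_\tau\psi = 0$ for $\tau > s_e$, we have
\begin{equation} \label{XTangent}
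  |\nabla_e X| \leq 2\varepsilon^{-1} \|\psi\|_\infty\, s_e.
\end{equation}
In particular, $X$ is tangent to the facets.

By \eqref{XTangent}, for small $|t|$ the map $\phi \mapsto \phi + tX$ sends the interior of $K_w$ into the interior and the boundary into the boundary. It is also injective for small $|t|$. The image of the interior is open by invariance of domain, and it is relatively closed in the interior by compactness. So the map is onto, and $\int \det(1 + t DX)\, \dd\mu_w = 1$. The coefficient of $t^2$ in this identity gives
\begin{equation} \label{DivBound}
  \int (\dv X)^2 \dd\mu_w = \int \operatorname{tr}\bigl((DX)^2\bigr) \dd\mu_w \leq \int |DX|^2 \dd\mu_w.
\end{equation}

{\em Step 2.} Let $A$ be an $\varepsilon$-cluster, and let $\mathcal{E}(A)$ be the sum of $|\nabla_e\psi|^2$ over its $\varepsilon$-tight edges. The oscillation $\operatorname{osc}_A \psi$ is at most $(|A|\, \mathcal{E}(A))^{1/2}$. For $\tau \leq \varepsilon$, the values of $\Pi_\tau\psi$ on $A$ lie between $\min_A \psi$ and $\max_A\psi$. Hence $|X_z - \psi_z| \leq \operatorname{osc}_A\psi$ for $z \in A$.

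Changing $\phi_y$ by $h$ changes the set of $\tau$-tight edges only for $\tau$ in a set of measure at most $2d|h|$. For almost every $\phi$, no slack equals $\varepsilon$. Then a small change of $\phi_y$ preserves the $\varepsilon$-clusters and affects $X$ only on the $\varepsilon$-cluster $A$ of $y$. So $|\partial X_z/\partial\phi_y| \leq 2d\varepsilon^{-1} \operatorname{osc}_A\psi$ for $z \in A$, and this derivative vanishes for $z \notin A$. Altogether,
\begin{equation*}
  \|\nabla(X - \psi)\|^2 \leq 4d \sum_A |A|^3 \mathcal{E}(A), \qquad |DX|^2 \leq \frac{4d^2}{\varepsilon^2} \sum_A |A|^3 \mathcal{E}(A).
\end{equation*}
An $\varepsilon$-cluster with $m \geq 2$ vertices has at least $m/(2d+1)$ vertices in $\Lambda$, and all of these satisfy $\sigma_z < \varepsilon$. At most $(2d)^{2m}$ connected sets of $m$ vertices contain a given vertex. By Lemma~\ref{LemmaSlack},
\begin{equation*}
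  \E \sum_A |A|^3 \mathcal{E}(A) \leq \|\nabla\psi\|^2 \sum_{m \geq 2} m^3 (2d)^{2m} \delta(\varepsilon)^{m/(2d+1)}.
\end{equation*}
Choose $\varepsilon$, depending only on $d$ and $U$, such that the last series is at most $1/(16d)$. In view of \eqref{DivBound}, both required estimates follow.
\end{proof}

\end{document}
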